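\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[top=25mm,bottom=25mm,left=20mm,right=20mm]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathtools,enumitem,bm}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sE}{\mathsf E}
\newcommand{\sB}{\mathsf B}
\newcommand{\sD}{\mathsf D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ex}{\bm e}
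\newcommand{\dif}{\mathrm d}
\newcommand{\ind}[1]{\mathbf 1_{#1}}
\DeclareMathOperator{\den}{den}

\begin{document}

\title{Multiparameter polynomial ergodic theorems in Zygmund classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $k$-parameter ergodic averages along arbitrary integer polynomials, for any number of commuting transformations, converge almost everywhere and have an integrable maximal function on $L(\log L)^k(\log\log L)^{4k}$. This is an endpoint form of the multiparameter Bellow--Furstenberg problem, which was recently solved on $L^p$, $p>1$. The power $k$ of the logarithm is optimal for the dominated ergodic theorem, even for a single transformation. For polynomial flows we obtain the analogous result with $k$ replaced by the rank of the matrix of exponents. The proofs combine martingale deviation estimates, a multifrequency inequality that needs no variational input, and hypercontractivity on arithmetic progressions.
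\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main result}

Let $(X,\mathcal B(X),\mu_X)$ be a probability space with commuting invertible measure-preserving transformations $T_1,\dots,T_d$. For $\mathcal P=\{P_1,\dots,P_d\}\subset\ZZ[{\rm m}_1,\dots,{\rm m}_k]$ and $M\in\ZZ_+^k$ put
\begin{equation}\label{eq:av}
A_M^{\mathcal P}f(x)\coloneqq\frac1{M_1\cdots M_k}\sum_{m_1=1}^{M_1}\cdots\sum_{m_k=1}^{M_k}f\big(T_1^{P_1(m)}\cdots T_d^{P_d(m)}x\big),\qquad A_*^{\mathcal P}f\coloneqq\sup_{M\in\ZZ_+^k}|A_M^{\mathcal P}f|.
\end{equation}
Convergence always means unrestricted convergence, as $\min\{M_1,\dots,M_k\}\to\infty$. We write $L(\log L)^a(\log\log L)^b$ for the class of $f$ such that $|f|\log^a(3+|f|)(\log\log(30+|f|))^b$ is integrable.

The linear case $d=k$, $P_j(m)=m_j$, is due to Dunford \cite{D} and Zygmund \cite{Z}, and its natural setting is the scale of these classes. The averages converge almost everywhere on $L(\log L)^{k-1}$, and the maximal function is integrable on $L(\log L)^k$.

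Polynomial orbits are much harder. Bourgain \cite{B} treated $d=k=1$ on $L^p$, $p>1$, and Buczolich and Mauldin \cite{BM} showed that his theorem fails on $L^1$. Bourgain, Mirek, Stein and Wright \cite{BMSW} handled $d=1$ and all $k$. Kosz, Langowski, Mirek and Plewa \cite{KLMP} proved the general statement for flows and put it forward as evidence for the discrete conjecture, known as the multiparameter Bellow--Furstenberg problem. That conjecture is now a theorem.

\begin{theorem}[Hejna-\L y\.zwa, Kim, Langowski, Mirek, Song and Wright \cite{HKL}]\label{thm:HKL}
For every $p\in(1,\infty)$ the operator $A_*^{\mathcal P}$ is bounded on $L^p(X)$, and $A_M^{\mathcal P}f$ converges almost everywhere for every $f\in L^p(X)$.
\end{theorem}

We show that polynomial orbits can be handled in the Zygmund classes as well. In the dominated ergodic theorem they require the same power of the logarithm as linear orbits do.

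\begin{theorem}[Endpoint multiparameter ergodic theorem]\label{thm:main}
Let $d,k\in\ZZ_+$, and let $X$, $T_1,\dots,T_d$ and $\mathcal P$ be as in \eqref{eq:av}.
\begin{itemize}
\item[\rm(i)] \textit{(Maximal ergodic theorem)} For $p\in(1,2]$ and $p'=p/(p-1)$ we have
\[
\|A_*^{\mathcal P}f\|_{L^p(X)}\lesssim_{k,\deg\mathcal P}\big(p'\log^4p'\big)^k\|f\|_{L^p(X)}.
\]
The implicit constant is independent of $p$, of $d$, and of the coefficients of the polynomials.
\item[\rm(ii)] \textit{(Dominated ergodic theorem)} If $f\in L(\log L)^k(\log\log L)^{4k}$, then $A_*^{\mathcal P}f\in L^1(X)$.
\item[\rm(iii)] \textit{(Pointwise ergodic theorem)} For the same $f$, the averages $A_M^{\mathcal P}f$ converge almost everywhere and in $L^1(X)$.
\end{itemize}
\end{theorem}

One transformation is enough to show that the exponent $k$ in (i) and (ii) is the right one.

\begin{proposition}\label{prop:sharp}
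Let $d=1$ and $P_1(m)=m_1m_2^2\cdots m_k^k$.
\begin{itemize}
\item[\rm(a)] The best constant in Theorem \ref{thm:main}{\rm(i)} is $\gtrsim_k(p')^k$.
\item[\rm(b)] For $0\le a<k$ there are a system and $f\in L(\log L)^a$ with $A_*^{\mathcal P}f\notin L^1$.
\item[\rm(c)] For $0\le a<k-1$ there are a system and $f\in L(\log L)^a$ whose averages diverge almost everywhere.
\end{itemize}
\end{proposition}

We add three comments.
\begin{enumerate}[label={\arabic*}.]
\item We know of no earlier estimate beyond $\bigcup_{p>1}L^p$ for discrete averages along general polynomials in $k\ge2$ variables over unrestricted rectangles. One-parameter Orlicz results for related singular averages include \cite{STW} for continuous Radon transforms and \cite{Tr} for the primes.
\item The proof of (i) and (ii) uses neither Theorem \ref{thm:HKL} nor the Ionescu--Wainger theorem \cite{IW}. Theorem \ref{thm:HKL} is needed only to supply a dense class in (iii).
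\item Two gaps remain. We do not know whether the iterated logarithms are necessary. For almost everywhere convergence alone, our results place the critical power of the logarithm in $[k-1,k]$ but do not determine it.
\end{enumerate}

\subsection{Flows and transformations}

Let $(T_1^t),\dots,(T_d^t)$ be commuting, jointly measurable, measure-preserving flows on $X$, and let $\mathcal P\subset\RR[{\rm t}_1,\dots,{\rm t}_k]$. Define $\mathcal A_M^{\mathcal P}$ for $M\in\RR_+^k$, and $\mathcal A_*^{\mathcal P}$, by replacing the sums in \eqref{eq:av} with an integral over $\prod_i[0,M_i]$. On $L^p$, $p>1$, the maximal inequality is due to Ricci and Stein \cite{RS} and convergence is proved in \cite{KLMP}. Let $r\le k$ be the dimension of the space spanned by the exponents of the monomials occurring in $\mathcal P$. This is the rank which measures the gluing of parameters in \cite{KLMP}.

\begin{theorem}[Endpoint ergodic theorem for flows]\label{thm:flow}
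For $p\in(1,2]$ we have
\[
\|\mathcal A_*^{\mathcal P}f\|_{L^p(X)}\lesssim_{k,\deg\mathcal P}(p'\log p')^r\|f\|_{L^p(X)}.
\]
If $f\in L(\log L)^r(\log\log L)^r$, then $\mathcal A_*^{\mathcal P}f\in L^1(X)$ and $\mathcal A_M^{\mathcal P}f$ converges almost everywhere.
\end{theorem}

The polynomial in Proposition \ref{prop:sharp} has $r=1$. Thus, near $L^1$, parameters that are glued together for flows can remain independent for transformations.

\subsection{General reductions and strategy of the proof}

Part (ii) of Theorem \ref{thm:main} follows from (i) by Yano's extrapolation argument. If $E_a=\{2^a\le|f|<2^{a+1}\}$ with $a\ge2$, then (i) with $p'=a$ gives
\[
\|A_*^{\mathcal P}(f\ind{E_a})\|_{L^1}\lesssim(a\log^4a)^k2^a\mu_X(E_a)^{1-1/a}\lesssim(a\log^4a)^k\big(2^a\mu_X(E_a)+2^{-a}\big),
\]
and this is summable. It follows that $\|A_*^{\mathcal P}(f\ind{|f|>N})\|_{L^1}\to0$ as $N\to\infty$, so Theorem \ref{thm:HKL} yields (iii). For flows one uses \cite{KLMP} in place of Theorem \ref{thm:HKL}.

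Let $d_0=\deg\mathcal P$, $\Gamma=\{0,\dots,d_0\}^k\setminus\{0\}$ and $\cQ(m)=(m^\gamma)_{\gamma\in\Gamma}$. For $n\in\NN^k$ and $f\colon\ZZ^\Gamma\to\mathbb C$ set
\begin{equation}\label{eq:An}
A_nf(x)\coloneqq\EE_{m\in\ZZ^k\cap\prod_i[2^{n_i},2^{n_i+1})}f(x-\cQ(m)).
\end{equation}
By positivity it is enough to treat dyadic boxes. Every polynomial map is an affine image of $\cQ$. Hence Calder\'on transference \cite{Ca} reduces Theorem \ref{thm:main} to the following statement.

\begin{theorem}\label{thm:disc}
For $p\in(1,2]$ we have $\|\sup_{n\in\NN^k}|A_nf|\|_{\ell^p}\lesssim_{k,d_0}(p'\log^4p')^k\|f\|_{\ell^p}$.
\end{theorem}

We work on the dual side. For disjoint sets $F_n$ with union $F$, we show that $\sum_nA_n^*\ind{F_n}\lesssim(q\log^4q)^k$ outside a set of size $O(e^{-q}|F|)$. There are four steps.

The first is the continuous estimate. A Radon measure is singular, so each scale interacts with about $q$ finer scales. We show that the strong interactions occur, at a typical point, on few hyperplanes in the space of scales, where induction on $k$ applies.

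The second is a multifrequency inequality for fractions with denominators up to $R$. Summing trivially over the denominators loses $R^{1/2}$, which is exactly what Weil's bound for complete sums returns. A small power saving is therefore enough, and we get one by grouping denominators, a device that goes back to Bourgain's work on the squares.

The third step approximates $A_n$ by its major arc part in the maximal norm on $\ell^2$. It uses a form of the major arc rigidity that is central in \cite{HKL}.

The fourth is a large deviation inequality for trigonometric polynomials weighted by Gauss sums. It gives a probability $e^{-q}$ from information modulo integers of size only $\exp(Cq\log^3q)$. This near-linear dependence on $q$ is what produces the exponent $k$. The proof adapts the global hypercontractivity of Keller, Lifshitz and Marcus \cite{KLM}, whose use with rational frequencies is due to Green and Sawhney \cite{GS}.

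\subsection{Structure of the paper}
Section \ref{sec:not} fixes notation. Sections \ref{sec:cont}--\ref{sec:ld} carry out the four steps, and Theorem \ref{thm:flow} is obtained in Section \ref{sec:cont}. Theorem \ref{thm:disc} and Proposition \ref{prop:sharp} are proved in Section \ref{sec:end}.

\section{Notation}\label{sec:not}

\subsection{Basic notation}
We write $\NN=\{0,1,\dots\}$ and $\ex(t)=e^{2\pi\bm it}$. The symbol $\EE$ denotes an average, the mean value of a periodic function, or an expectation. From now on $\Gamma\subset\ZZ^k\setminus\{0\}$ is finite and $d=|\Gamma|$. Outside Section \ref{sec:cont} it is the set used in \eqref{eq:An}. Implicit constants, and constants $c,C>0$ which may change from line to line, depend only on $k$ and $\Gamma$. In particular they never depend on the exponents $p,q$.

For $n\in\ZZ^k$ put $\Gamma n=(\gamma\cdot n)_{\gamma\in\Gamma}$. Adding a number to a vector means adding it to each coordinate. By monotone convergence we may assume that only finitely many $n$ occur in our sums.

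\subsection{Averaging operators}
On $\RR^\Gamma$, let $\sE^\gamma_a$ be the conditional expectation in the variable $x_\gamma$ with respect to the dyadic intervals of length $2^a$. Let $\sB^\gamma_a$ be the average in $x_\gamma$ over $[x_\gamma-2^a,x_\gamma+2^a]$. For $S\subseteq\Gamma$ put $\sE^S_j=\prod_{\gamma\in S}\sE^\gamma_{j_\gamma}$ and $\sB_j^S=\prod_{\gamma\in S}\sB^\gamma_{j_\gamma}$, omitting $S$ if $S=\Gamma$. For $g\ge0$ we have $\sE_j^Sg\lesssim\sB^S_jg$. The dual of the strong maximal theorem states that, for $g_i\ge0$ and arbitrary scales $j(i)$,
\begin{equation}\label{eq:doob}
\Big\|\sum_i\sB^S_{j(i)}g_i\Big\|_q\lesssim q^d\Big\|\sum_ig_i\Big\|_q,\qquad 1\le q<\infty.
\end{equation}

\subsection{Distributional estimates}
Throughout, $(F_n)$ are disjoint sets whose union $F$ has finite positive measure, and $\|h\|_{(q)}\coloneqq|F|^{-1/q}\|h\|_q$.

\begin{lemma}\label{lem:tail}
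Let $L\gtrsim1$ be increasing on $[2,\infty)$, with $L(2q)\lesssim L(q)$.
\begin{itemize}
\item[\rm(a)] If $h\ge0$, $\|h\|_1\lesssim|F|$, and $|\{h>CL(q)\}|\lesssim e^{-q}|F|$ for all large $q$, then $\|h\|_{(q)}\lesssim L(q)$.
\item[\rm(b)] Let $\nu^n$ be probability measures on $\RR^d$ or $\ZZ^d$. If $\|\sum_n\nu^n*\ind{F_n}\|_{(q)}\lesssim L(q)$ for all $(F_n)$ and all large $q$, then $\|\sum_n\nu^n*g_n\|_q\lesssim L(q)\|\sum_n|g_n|\|_q$ for $q\ge2$. Equivalently, $\sup_n|\nu^n*f|$ has norm $O(L(p'))$ on $L^p$, $1<p\le2$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), use the $L^1$ bound below the level $CL(q)$, and the tail bounds with exponents $2^aq$, $a\ge0$, above it.

For (b), linearize the maximal operator. It suffices to bound $Tg=\sum_n\nu^n*(g\ind{X_n})$, where $(X_n)$ is any partition of the space. Let $E_a=\{2^a\le|g|<2^{a+1}\}$. Using the hypothesis with exponent $q/2$ for $a\ge b$ and $2q$ for $a<b$, we get
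\[
|\{|Tg|>CL(q)2^b\}|\le\sum_a|\{T\ind{E_a}>C'L(q)2^{b-a-|a-b|/4}\}|\le\sum_a2^{(a-b)q-|a-b|q/4}|E_a|.
\]
Multiply by $2^{bq}$ and sum over $b$. Bounded $q$ are covered by interpolation with $L^1$.
\end{proof}

\subsection{Fractions and progressions}
For $\alpha\in(\QQ/\ZZ)^d$ let $\den\alpha$ be its order. A progression of modulus $W$ is a set $\PP=a+W\ZZ^d$. For a function $\fc$ on $(\QQ/\ZZ)^d$ put
\[
\fc_\PP(\beta)\coloneqq\sum_{\alpha:\,W\alpha=\beta}\fc(\alpha)\ex(\alpha\cdot a).
\]
These are the coefficients of $\sum_\alpha\fc(\alpha)\ex(\alpha\cdot x)$ restricted to $x=a+Wy$, and $|\fc_\PP|$ does not depend on the choice of $a$. If $\fc(\alpha)=\sum_xh(x)\ex(-\alpha\cdot x)$, then
\begin{equation}\label{eq:restr}
\fc_\PP(\beta)=W^d\sum_yh(a+Wy)\ex(-\beta\cdot y).
\end{equation}
Averaging over the progressions $\PP'\subseteq\PP$ of modulus $VW$, we have Parseval's identity
\begin{equation}\label{eq:pars}
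\EE_{\PP'}|\fc_{\PP'}(\beta')|^2=\sum_{\beta:\,V\beta=\beta'}|\fc_\PP(\beta)|^2.
\end{equation}

Fix an even Schwartz function $\phi\ge0$ on $\RR$ which is positive on $[-1,1]$, has integral $1$, and has Fourier transform $\hat\phi$ supported in $[-1,1]$. Majorizing a cube by a product of dilates of $\phi$ and using Poisson summation, we obtain
\begin{equation}\label{eq:poisson}
\sum_{y\in I\cap\ZZ^d}\Psi(y)\lesssim N^d\,\EE\Psi
\end{equation}
whenever $I$ is a cube of side $N$ and $\Psi\ge0$ is a trigonometric polynomial whose frequencies have denominators smaller than $N$.

\section{Endpoint maximal inequality for continuous Radon operators}\label{sec:cont}

In this section $\Gamma\subset\ZZ^k\setminus\{0\}$ is any finite set, and $\mu$ is the image of Lebesgue measure on $[1,2]^k$ under $u\mapsto(u^\gamma)_{\gamma\in\Gamma}$. The functions $1,u^\gamma$ are analytic and linearly independent, so van der Corput's lemma gives $|\hat\mu(\xi)|\lesssim(1+|\xi|)^{-c}$. For a measure $\nu$ on $\RR^S$ and $j\in\ZZ^S$, let $\nu_j$ be its image under $x\mapsto(2^{j_\gamma}x_\gamma)$. Put $L_k(q)=(q\log q)^k$.

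\begin{theorem}\label{thm:cont}
For $q\ge2$ we have $\|\sum_{n\in\ZZ^k}\mu_{\Gamma n}*g_n\|_q\lesssim L_k(q)\|\sum_n|g_n|\|_q$.
\end{theorem}

We argue by induction on $k$, the case $k=0$ being trivial.

\subsection{Admissible families and hyperplanes}
Call a family $(\nu^n)$ of positive measures on some $\RR^N$ \emph{admissible} if $\nu^n\lesssim\int Z_*\mu_{\Gamma n}\,\dif\pi(Z)$, where $\pi$ is a probability measure on linear maps $Z\colon\RR^\Gamma\to\RR^N$. By transference and Minkowski's inequality, an estimate as in Theorem \ref{thm:cont} passes to all admissible families, uniformly in $N$ and $\pi$.

Let $\gamma\in\Gamma$ and $z\in\RR^N$. Convolving $\nu^n$ with the uniform probability measure on the segment $[-1,1]2^{\gamma\cdot n}z$ preserves admissibility, uniformly in $z$. Indeed $t2^{\gamma\cdot n}z=2^{\gamma\cdot n}u^\gamma(t'z)$, and $t'=tu^{-\gamma}$ has a bounded density on a bounded interval. In particular we may compose with the operators $\sB^\gamma_{\gamma\cdot n+s}$, uniformly in $s\in\ZZ$.

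The induction hypothesis implies that, for admissible $(\nu^n)$ and $\gamma\in\Gamma$,
\begin{equation}\label{eq:hyp}
\sum_{a\in\ZZ}\Big\|\sum_{n:\,\gamma\cdot n=a}\nu^n*\ind{F_n}\Big\|_q^q\le\big(CL_{k-1}(q)\big)^q|F|.
\end{equation}
To see this, note that $\mu_{\Gamma n}$ is comparable to the image of Lebesgue measure on $n+[0,1]^k$ under $v\mapsto(2^{\gamma'\cdot v})_{\gamma'\in\Gamma}$. A change of variables in $GL_k(\ZZ)$ turns the hyperplane into $\{n_k={\rm const}\}$ and maps the unit cube into $O(1)$ unit cubes. For fixed $v_k$ we then have, up to a fixed translation, a linear image of a family with $k-1$ parameters.

In the same way, if $\Gamma$ has rank $r$ we can make $\Gamma v$ depend on only $r$ coordinates. Theorem \ref{thm:cont} therefore implies Theorem \ref{thm:flow}.

\subsection{Maximal inequality for boxes}
The next lemma follows the scheme of Martikainen \cite{Mar}: a product square function estimate, a weighted $L^2$ estimate, and absorption. Boxes with monomial sides are also studied in \cite{Sor}, and we claim no novelty for this lemma.

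\begin{lemma}\label{lem:box}
For $1<p\le3/2$ we have $\|\sup_n\sB_{\Gamma n}|f|\|_p\lesssim(p')^k\|f\|_p$.
\end{lemma}

\begin{proof}
Adding coordinates, we may assume that $\Gamma$ contains $\pm e_1,\dots,\pm e_k$. Let $N<\infty$ be the best constant. By the one-third trick it suffices to estimate $\sup_n\sE_{\Gamma n}f$ for an arbitrary dyadic grid and bounded, compactly supported $f\ge0$. Put $\Delta^\gamma_a=\sE^\gamma_a-\sE^\gamma_{a+1}$, with products $\Delta^S_j$ as before. Choose $\epsilon_\gamma\in(0,1)$ which together with $1$ are linearly independent over $\QQ$. Then
\[
\sE_{\Gamma n}f=\sum_{j\in\ZZ^\Gamma}\ind{\Pi(j)}(n)\Delta_jf,\qquad\Pi(j)\coloneqq\{v\in\RR^k:\gamma\cdot v\le j_\gamma+\epsilon_\gamma\text{ for all }\gamma\in\Gamma\},
\]
and $\Pi(j)$ is empty or a simple polytope.

Fix a generic $\zeta\in\RR^k$. For each basis $S\subseteq\Gamma$ of $\RR^k$, split $S=S^+\cup S^-$ according to the signs of the coordinates of $\zeta$ in that basis. The Lawrence--Varchenko formula \cite[Theorem 3.2]{KSW} says that
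\[
\ind{\Pi(j)}(n)=\sum_S(-1)^{|S^-|}\prod_{\gamma\in S^+}\ind{\gamma\cdot n\le j_\gamma}\prod_{\gamma\in S^-}\ind{\gamma\cdot n>j_\gamma},
\]
where $S$ runs over the bases whose hyperplanes meet in a vertex of $\Pi(j)$. This condition on $S$ reads $j_\gamma\ge J_\gamma(j_S)$ for $\gamma\notin S$, with integers $J_\gamma(j_S)$ such that $(j_S,J(j_S))$ lies within $O(1)$ of $\Gamma\ZZ^k$. Therefore
\[
\sup_n\sE_{\Gamma n}f\lesssim\sum_S\sup_{j\in\ZZ^S}|\sE^S_jf_S|,\qquad f_S\coloneqq\sum_{j\in\ZZ^S}h_j,\quad h_j\coloneqq\Delta^S_j\sE^{\Gamma\setminus S}_{J(j)}f.
\]
The product martingale maximal function is controlled in $L^p$ by the square function, uniformly for $1\le p\le3/2$ \cite[Section 2]{Mar}. So we need to bound $\|(\sum_jh_j^2)^{1/2}\|_p$.

Let $\varphi(h,w)=h^2w^{p-2}$ for $|h|\le w$. Minimizing its Hessian form over $\dif w$ gives $2\frac{p-1}{3-p}w^{p-2}(\dif h)^2$. Hence $\varphi$ is convex, and telescoping along one dyadic filtration gives
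\[
\sum_a\int\varphi(\Delta_a^\gamma h,\sE^\gamma_{a+1}w)\lesssim p'\int\varphi(h,w).
\]
Apply this in the $k$ coordinates of $S$ in turn, starting from $h=w=f$, and then use Jensen's inequality in the other coordinates. With $w_j=\sE^S_{j+1}\sE^{\Gamma\setminus S}_{J(j)}f$ we obtain $\sum_j\int\varphi(h_j,w_j)\lesssim(p')^k\|f\|_p^p$. Also $\|\sup_jw_j\|_p\lesssim N\|f\|_p$. H\"older's inequality now gives $N\lesssim N^{1-p/2}(p')^{k/2}$, which proves the lemma.
\end{proof}

\subsection{A deviation inequality}
We use the exponential martingale of Bennett and Freedman \cite{Fr} in the following form.

\begin{lemma}\label{lem:dev}
Let $s\in\ZZ_+$ and $\gamma\in\Gamma$. Let $0\le H_a\le1$ be finitely many integrable functions with $\sE^\gamma_{a-s}H_a=H_a$. Put $\Sigma=\sum_aH_a$ and $\Sigma'=\sum_a\sE^\gamma_{a+s}H_a$. Then for $\theta,t,q\ge1$,
\begin{gather}
|\{\theta\Sigma>e^\theta\Sigma'+2st\}|\le2e^{\theta-t}\|\Sigma\|_1,\label{eq:dev1}\\
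\|\Sigma\|_q\le e^\theta\|\Sigma'\|_q+C\theta^{-1}sq\,(e^\theta\|\Sigma\|_1)^{1/q}.\label{eq:dev2}
\end{gather}
\end{lemma}

\begin{proof}
Restrict $a$ to a residue class modulo $2s$, and put $\Xi=\prod_a\big(e^{\theta H_a}/\sE^\gamma_{a+s}e^{\theta H_a}\big)$. Integrating out the factors in increasing order of $a$ shows that $\int(\Xi-1)=0$. Since $\log\sE^\gamma_{a+s}e^{\theta H_a}\le e^\theta\sE^\gamma_{a+s}H_a$, we get
\[
\int(\Xi-1)_+=\int(1-\Xi)_+\le e^\theta\sum_a\|H_a\|_1.
\]
Thus $|\{\Xi>e^t\}|\le2e^{\theta-t}\sum_a\|H_a\|_1$. Summing over the $2s$ classes gives \eqref{eq:dev1}. For \eqref{eq:dev2}, estimate the $q$-th moment of $(\theta\Sigma-e^\theta\Sigma')_+$ by its $L^1$ norm below the level $2s$ and by \eqref{eq:dev1} above it.
\end{proof}

\begin{lemma}\label{lem:lag}
If $(\nu^n)$ is admissible and $\nu^n$ is supported where $|x_\gamma|\lesssim2^{\gamma\cdot n+s}$ for all $\gamma$, then
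\[
\Big\|\sum_n\sE_{\Gamma n-s}(\nu^n*\ind{F_n})\Big\|_{(q)}\lesssim sq\,L_{k-1}(q).
\]
\end{lemma}

\begin{proof}
We replace $\sE^\gamma_{\gamma\cdot n-s}$ by $\sE^\gamma_{\gamma\cdot n+s}$ for one $\gamma$ at a time. At the step for $\gamma$, let $H_a$ be the part of the current sum with $\gamma\cdot n=a$. By \eqref{eq:hyp}, all $H_a$ are at most $\lambda=CL_{k-1}(q)$ outside a set of measure $e^{-q}|F|$. Apply \eqref{eq:dev1} to $\lambda^{-1}H_a\ind{H_a\le\lambda}$ with $\theta=1$ and $t=q$. Outside a set of measure $O(e^{-q}|F|)$, the current sum is at most $e$ times the next one plus $2sq\lambda$.

The last sum is $\lesssim\sum_n\sB_{\Gamma n+s+C}\ind{F_n}$. By Lemma \ref{lem:box}, dilation and duality, this is $O(q^k)$ outside a set of measure $e^{-q}|F|$. Lemma \ref{lem:tail}(a) finishes the proof.
\end{proof}

\subsection{Decomposition}
We start from the inclusion--exclusion decomposition of \cite{KLMP}. Let $\Pi_\gamma$ act on a measure by integrating out $x_\gamma$ and replacing it with the uniform distribution on $[-1,1]$. Expanding $\mu=\prod_\gamma(\Pi_\gamma+(I-\Pi_\gamma))\mu$, we find
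\[
\sum_n\mu_{\Gamma n}*\ind{F_n}=\sum_{S\subseteq\Gamma}\sum_{j\in\ZZ^S}\sigma^S_j*G^S_j,\qquad G_j^S\coloneqq\sum_{n:\,(\Gamma n)_S=j}\sB^{\Gamma\setminus S}_{\Gamma n}\ind{F_n}.
\]
Here $\sigma^S$ is a compactly supported measure on $\RR^S$, acting in the variables of $S$. It has integral zero in each of them, and $|\widehat{\sigma^S}(\xi)|\lesssim(1+|\xi|)^{-c}$.

Lemma \ref{lem:box} handles $S=\emptyset$. Fix $S\ne\emptyset$, drop the superscript from $\sigma^S$ and $G^S_j$, and let $q$ be large. Consider the orthogonal projections
\[
\sD_{j,s}\coloneqq\prod_{\gamma\in S}(\sE^\gamma_{j_\gamma-s}-\sE^\gamma_{j_\gamma+s}),
\]
which increase to the identity as $s\to\infty$. For $s\ge2$ a power of two, define
\[
X_j\coloneqq(\sD_{j,s}-\sD_{j,s/2})(\sigma_j*G_j),\qquad U_j\coloneqq\sum_{e\in\{\pm s,\pm s/2\}^S}\sE^S_{j+e}(|\sigma_j|*G_j).
\]
Both $|X_j|$ and $|\sD_{j,s}(\sigma_j*G_j)|$ are $\lesssim U_j$. Moreover $U_j\lesssim\sum_{(\Gamma n)_S=j}\sE_{\Gamma n-s}(\nu^n*\ind{F_n})$ for a family as in Lemma \ref{lem:lag}. That lemma and \eqref{eq:hyp} give
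\begin{equation}\label{eq:U}
\Big\|\sum_jU_j\Big\|_{(q)}\lesssim sq\,L_{k-1}(q),\qquad\Big\|\sup_a\sum_{j:\,j_\gamma=a}U_j\Big\|_{(q)}\lesssim L_{k-1}(q)\quad(\gamma\in S).
\end{equation}

Let $s_0$ be a power of two between $C_0\log q$ and $2C_0\log q$. By \eqref{eq:U}, the terms $\sD_{j,s_0}(\sigma_j*G_j)$ contribute $O(L_k(q))$. We will show that
\begin{equation}\label{eq:X}
\Big\|\sum_jX_j\Big\|_{(q/2)}\lesssim2^{-cs/q}\,q\,L_{k-1}(q),\qquad s>s_0.
\end{equation}
The sum of $2^{-cs/q}$ over the powers of two is $O(\log q)$, so \eqref{eq:X} and Lemma \ref{lem:tail}(b) imply Theorem \ref{thm:cont}. We take $C_0$ so large that each fixed power of $qs$ below is absorbed by the accompanying factor $2^{-cs}$.

\subsection{Small values}
The operator $G\mapsto(I-\sD_{0,s})(\sigma*G)$ has norm $O(2^{-cs})$ on $L^2(\RR^S)$. Indeed, $\|(I-\sE^\gamma_{-s})(\sigma*G)\|_2\lesssim2^{-cs}\|G\|_2$ by the Fourier decay of $\sigma$. Also $\|\sE^\gamma_s(\sigma*G)\|_2\lesssim2^{-s/2}\|G\|_2$, because $\sigma$ has integral zero in $x_\gamma$ and a bounded translation changes $\sE^\gamma_sG$ by $O(2^{-s/2}\|G\|_2)$. Rescaling and localizing, we find $c_1>0$ such that, with $\delta\coloneqq2^{-c_1s}$,
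\begin{equation}\label{eq:loc}
\sE^S_{j+s}(X_j^2)\lesssim\delta^4\,\sB^S_{j+s+C}(G_j^2).
\end{equation}

Write $X_j=\sD_{j,s}X_j'+\sD_{j,s}X_j''$, where $X_j'=X_j\ind{|X_j|\le\delta^2}$ and $X_j''=X_j-X_j'$. Burkholder's martingale transform inequality, Khintchine's inequality and \eqref{eq:U} give
\[
\Big\|\sum_j\sD_{j,s}X_j'\Big\|_{(q/2)}\le(qs)^C\Big\|\Big(\sum_j|X_j'|^2\Big)^{1/2}\Big\|_{(q/2)}\lesssim(qs)^C\delta\Big\|\sum_jU_j\Big\|_{(q/4)}^{1/2}\le\delta^{1/2}.
\]
The other part satisfies
\[
|\sD_{j,s}X_j''|\le w_j\coloneqq\sum_{e\in\{\pm s\}^S}\sE^S_{j+e}|X_j''|\lesssim U_j.
\]
Since $|X_j''|\le\delta^{-2}X_j^2$ and $\sum_jG_j^2\le(\sum_jG_j)^2$, estimates \eqref{eq:loc} and \eqref{eq:doob} yield
\begin{equation}\label{eq:w}
\Big\|\sum_j\sE^S_{j+s}w_j\Big\|_{(q)}\le\delta,\qquad\sum_j\|w_j\|_1\le\delta|F|.
\end{equation}

\subsection{Large values and exceptional hyperplanes}
It remains to bound $\sum_jw_j$. Label the coordinates of $S$ by $1,\dots,m$. Put $\sE_j^{\le i}=\prod_{l\le i}\sE^l_{j_l+s}$, $\sE^{<i}_j=\sE_j^{\le i-1}$ and $\delta_i=\delta^{4^{i-m}}$. We construct $w_j=w^m_j\ge\dots\ge w^0_j\ge0$ such that $\sE^l_{j_l-s}w^i_j=w^i_j$ for $l\le i$, and
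\begin{equation}\label{eq:wi}
\Big\|\sum_j\sE^{\le i}_jw^i_j\Big\|_{(q)}\le\delta_i.
\end{equation}
For $i=m$ this is \eqref{eq:w}. Given $w^i$, set
\[
H_a\coloneqq\sum_{j:\,j_i=a}\sE_j^{<i}w^i_j,\qquad Z_a\coloneqq\{H_a>\delta_i^{1/2}\},\qquad w_j^{i-1}\coloneqq w^i_j\,\ind{\{\sE^{<i}_j\ind{Z_{j_i}}\le1/2\}}.
\]
Then $\sE^{<i}_jw_j^{i-1}\le2\sE_j^{<i}(\ind{Z_{j_i}^c}\sE_j^{<i}w^i_j)$. Use \eqref{eq:doob}, and then \eqref{eq:dev2} with $\theta=1$ for the functions $\delta_i^{-1/2}H_a\ind{Z_a^c}$. This gives
\[
\Big\|\sum_j\sE^{<i}_jw_j^{i-1}\Big\|_{(q)}\lesssim q^d\Big\|\sum_aH_a\ind{Z_a^c}\Big\|_{(q)}\lesssim q^d(\delta_i+sq\,\delta_i^{1/2}),
\]
which proves \eqref{eq:wi} for $i-1$.

Next we estimate the part that was removed. Let $\mathcal M$ be the composition of the dyadic maximal operators in the coordinates $l<i$, and let $\tilde Z_a=\{\mathcal M\ind{Z_a}>1/2\}$. Then
\begin{equation}\label{eq:rem}
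\sum_j(w^i_j-w_j^{i-1})\lesssim\sum_a\ind{\tilde Z_a}\sum_{j:\,j_i=a}U_j.
\end{equation}
Iterating the Fefferman--Stein inequality gives $\int(\mathcal Mg)^2h\lesssim\int g^2\mathcal M'h$ for $h\ge0$. Here the integration is in the coordinates $l<i$, and $\mathcal M'$ is the composition in the reverse order. By duality and $\ind{Z_a}\le\delta_i^{-1/2}H_a$,
\[
\Big\|\sum_a\sE^i_{a+s}\ind{\tilde Z_a}\Big\|_{(q)}\lesssim q^d\Big\|\sum_a\sE^i_{a+s}\ind{Z_a}\Big\|_{(q)}\le q^d\delta_i^{1/2},\qquad\sum_a|\tilde Z_a|\lesssim\delta_i^{1/2}|F|.
\]
We apply \eqref{eq:dev2} to $\ind{\tilde Z_a}$, this time with $e^\theta=\delta_i^{-1/8}$. Now $\theta\simeq s$, so the factor $s$ in \eqref{eq:dev2} cancels, and
\[
\Big\|\sum_a\ind{\tilde Z_a}\Big\|_{(q)}\lesssim q^d\delta_i^{3/8}+q\,\delta_i^{3/(8q)}\lesssim q\,2^{-cs/q}.
\]
By H\"older's inequality and the second estimate in \eqref{eq:U}, the sum \eqref{eq:rem} obeys the bound in \eqref{eq:X}. Finally $\|\sum_jw_j^0\|_{(q/2)}\le\delta_0$, by interpolating \eqref{eq:wi} with the $L^1$ bound in \eqref{eq:w}. This proves \eqref{eq:X}, and with it Theorems \ref{thm:cont} and \ref{thm:flow}. \qed

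\section{A multifrequency inequality}\label{sec:mf}

From here on $\Gamma=\{0,\dots,d_0\}^k\setminus\{0\}$.

\subsection{Gauss sums on progressions}
Let $G(\alpha)=\EE_{m\in\ZZ^k}\ex(\alpha\cdot\cQ(m))$. For $W\in\ZZ_+$ and $m_0\in\ZZ^k$ put
\[
G_{m_0}^W(\beta)\coloneqq\EE_{m\in\ZZ^k}\ex\big(\beta\cdot(\cQ(m_0+Wm)-\cQ(m_0))/W\big).
\]
For a progression $\PP$ of modulus $W$, the definitions give
\begin{equation}\label{eq:GP}
(G\fc)_\PP(\beta)=\EE_{m_0}G^W_{m_0}(\beta)\,\fc_{\PP+\cQ(m_0)}(\beta).
\end{equation}

\begin{lemma}\label{lem:gauss}
There are $\sigma>0$ and an integer $b\ge8/\sigma$ such that $\EE_{m_0}|G^W_{m_0}(\beta)|^2\le\kappa(\den\beta)$ for all $W$ and $\beta$. Here $\kappa$ is the multiplicative function given on prime powers by
\[
\kappa(\fp^i)=\min\{1,C/\fp\}\quad(1\le i\le b),\qquad\kappa(\fp^i)=\fp^{-\sigma i}\quad(i>b).
\]
In particular $|G(\alpha)|^2\le\kappa(\den\alpha)$.
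\end{lemma}

\begin{proof}
By the Chinese remainder theorem we may take $\beta\cdot\cQ=\pi/\fp^i$, where $\pi$ is an integer polynomial without constant term and $\pi\not\equiv0\pmod\fp$.

The classical estimate for complete sums \cite{ACK} is $|\EE_m\ex(\pi'(m)/\fp^t)|\lesssim\fp^{-ct}$, for $\pi'$ of bounded degree and nonconstant modulo $\fp$. By orthogonality, it implies that $\fp^t$ divides $\nabla\pi(m_0)$ for a proportion $O(\fp^{-ct})$ of $m_0$. The phase in $G^W_{m_0}(\beta)$ has linear coefficients $\nabla\pi(m_0)/\fp^i$. Taking $t=\lceil i/2\rceil$ gives the bound $O(\fp^{-ci})$, which is at most $\fp^{-\sigma i}$ for $i>b$ if $\sigma$ is small and $b$ is large.

It remains to prove the bound $C/\fp$ for large $\fp$. The congruence $\nabla\pi(m)\equiv0\pmod\fp$ holds for a proportion $O(1/\fp)$ of $m$. If $\fp\mid W$, the shifts $m\mapsto m+\fp^{i-1}h$ show that $G^W_{m_0}(\beta)=0$ unless $\nabla\pi(m_0)\equiv0\pmod\fp$. If $\fp\nmid W$, we may change variables and assume $W=1$. For $i\ge2$ the same shifts give $|G(\beta)|\lesssim1/\fp$. For $i=1$, choose a variable in which $\pi$ has positive degree modulo $\fp$. Weil's bound in that variable gives $|G(\beta)|\lesssim\fp^{-1/2}$.
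\end{proof}

Call $v\in\ZZ_+$ \emph{high} if every prime dividing $v$ does so with exponent larger than $b$. Then $\sum_{v\text{ high}}v^{-\sigma/4}<\infty$. Each integer is uniquely a product of coprime factors, one high and one with all exponents at most $b$. For $R\in\ZZ_+$ let
\[
\mathcal B_R\coloneqq\{\beta:\den\beta\mid r^b\text{ for some }r\le R\},\qquad[\fc]_R\coloneqq\Big(\sum_{\beta\in\mathcal B_R}|\fc(\beta)|^2\Big)^{1/2}.
\]
In particular $[\fc]_1=|\fc(0)|$.

Sort the fractions by the high part $v$ of the denominator and by the size of the radical of the other factor. By Lemma \ref{lem:gauss}, the divisor bound and \eqref{eq:pars}, for every $\tau\in(0,1)$,
\begin{equation}\label{eq:sort}
\sum_{Q<\den\alpha\le Q'}|G(\alpha)\fc(\alpha)|^2\lesssim_\tau\sum_{v,R}v^{-\sigma}R^{-1+\tau/2}\,\EE_{\PP\text{ of modulus }v}[\fc_\PP]_R^2.
\end{equation}
Here $v\le Q'$ is high, $R\le2Q'$ is a power of two, and $vR^b>Q$. If the averages on the right are at most $R^{1-\tau}$, then the sum is $O(Q^{-c})$. We allow $Q=1/2$, so that $\alpha=0$ can be included.

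\subsection{Grouping denominators}
Let $s$ be a large integer and consider $n$ with $\min_in_i\ge2s$. Define
\[
\Phi_n\coloneqq\widehat{\mu_{\Gamma n}},\qquad\Phi_n^s(\xi)\coloneqq\Phi_n(\xi)\prod_{\gamma\in\Gamma}\hat\phi(2^{\gamma\cdot n-s}\xi_\gamma),
\]
where $\hat\nu(\xi)=\int\ex(x\cdot\xi)\,\dif\nu(x)$. Then $\Phi^s_n$ is supported in $[-2^{-s},2^{-s}]^d$ and is the Fourier transform of a probability density $K_n$. For finitely supported functions $g_n$ on $\ZZ^d$ put $g=\sum_n|g_n|$ and
\begin{equation}\label{eq:ct}
\fc^t(\alpha)\coloneqq\sum_{n:\,\min_in_i\ge2s}\ \sum_{y\in\ZZ^d}K_n(y-t)g_n(y)\ex(-\alpha\cdot y),\qquad t\in\RR^d.
\end{equation}

\begin{proposition}\label{prop:mf}
There is $\tau=\tau(k)\in(0,1)$ with the following property. If $q\ge2$, $\PP$ has modulus $W$, and $W,R^b\le2^{s/10}$, then
\[
\big\|[\fc^t_\PP]_R\big\|_{L^q(\dif t)}\lesssim R^{(1-\tau)/2}L_k(q)\Big(W^d\sum_{y\in\PP}g(y)^q\Big)^{1/q}.
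\]
\end{proposition}

\begin{proof}
Let first $R=1$. Use \eqref{eq:restr}, and majorize $\phi(t)$ by $C(1+|t|)^{-2}$ in the definition of $K_n$. The new kernels form an admissible family. They change by a bounded factor on cubes of side $W$, because $W\le2^{\gamma\cdot n-s}$ for all $\gamma$. Extend $|g_n|$ from $\PP$ to be constant on the cubes $y+[0,W)^d$, and apply Theorem \ref{thm:cont}.

Now let $R\ge2$. Put $T_i=R^{(4k)^{i-k-1}}$ for $0\le i\le k+1$. For each $n$ there is $i\le k$ such that no coordinate of $n$ lies in $(T_i,T_{i+1}]$. Assign $n$ to one such $i$, and write $n=(n',n'')$, where $n'$ consists of the coordinates that are at most $T_i$. We fix $i$, the positions of these coordinates, and $n'$. For each $i$ there are $O(T_i^k)$ choices. It suffices to prove the estimate for the corresponding part of \eqref{eq:ct}, with the factor
\begin{equation}\label{eq:groups}
(R\log R/T_{i+1})^{1/2}
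\end{equation}
in place of $R^{(1-\tau)/2}$, because $T_i^kT_{i+1}^{-1/2}=T_i^{-k}\le T_0^{-k}$.

Split $y=(y',y'')$, where $y'$ collects the coordinates whose monomials involve only the primed variables. Split $t$, $\beta$, $\PP$ and the integration variable $u$ in $\mu_{\Gamma n}$ accordingly. By Minkowski's inequality we may freeze $u'$. Then $K_n(y)$ becomes a product $\psi(y')K''_{n''}(y'')$. Here $\psi$ is a fixed translate of a product of dilates of $\phi$, and $(K''_{n''})$ is admissible in the parameters $n''$, uniformly in $u'$. Let $\fc^{y',t''}$ be defined like \eqref{eq:ct} in the variables $y''$, using $K''_{n''}$ and $g_n(y',\cdot)$.

Let $d'$ be the number of coordinates of $y'$. By Poisson summation, $W^{d'}\psi(y'-t')$ is a probability measure on $\PP'$. Since $WR^{2b}<2^s$, the characters in \eqref{eq:restr} with $\beta'\in\mathcal B_R$ are orthonormal for this measure. Bessel's and Jensen's inequalities give
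\[
\int[\fc^t_\PP]_R^q\,\dif t\le W^{d'}\sum_{y'\in\PP'}\int\big[\fc^{y',t''}_{\PP''}\big]_R^q\,\dif t''.
\]
Divide the integers $r\le R$ into $O(R\log R/T_{i+1})$ groups, each of size at most $\lceil T_{i+1}/(10b\log_2R)\rceil$. The least common multiple $V$ of the numbers $r^b$ in a group satisfies
\[
VW\le2^{s/5+T_{i+1}/10}\le2^{\gamma\cdot n-s}
\]
for every coordinate $\gamma$ of $y''$, because $\gamma\cdot n\ge\max\{2s,T_{i+1}\}$ there. By \eqref{eq:pars}, the sum of squares over $\{\beta'':V\beta''=0\}$ is the mean square of the zeroth coefficients on the subprogressions of modulus $VW$. The argument for $R=1$ applies to each of these. Summing over the groups with the triangle inequality in $L^{q/2}$ gives the factor \eqref{eq:groups}.
\end{proof}

\section{Major arc approximation}\label{sec:app}

\subsection{Maximal norms}
For a family of multipliers $(m_n)$ on $\RR^d$ or $\TT^d$, let $\|m_n\|_*$ be the $L^2$ norm of the associated maximal operator. By transference, it does not increase under composition with a linear map, which on tori must have integer entries. For families supported in $[-1/4,1/4]^d$, the norm on $\TT^d$ is controlled by the norm on $\RR^d$ \cite[Proposition 2.1]{MSW}. If $b_\omega$ are multipliers independent of $n$, then Cauchy--Schwarz and Plancherel give
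\begin{equation}\label{eq:rand}
\|\EE_\omega b_\omega m_{n,\omega}\|_*\le\sup_\xi\big(\EE_\omega|b_\omega(\xi)|^2\big)^{1/2}\sup_\omega\|m_{n,\omega}\|_*.
\end{equation}

Let $\fm_n$ be the multiplier of $A_n$. For a finite set $\mathcal R$ of fractions put
\[
\ft_n^{s,\mathcal R}(\xi)\coloneqq\sum_{\alpha\in\mathcal R}G(\alpha)\Phi_n^s(\xi-\alpha),
\]
and write $\ft_n^{s,Q}$ if $\mathcal R=\{\alpha:\den\alpha\le Q\}$. Let $\theta=1/(20b)$. Applying the transposed operators to $g_n$ and summing over $n$ gives $\sum_{\alpha\in\mathcal R}G(\alpha)\ex(\alpha\cdot x)\fc^x(\alpha)$. If the denominators are at most $2^{\theta s}$, the terms of this sum have disjoint spectra. Thus \eqref{eq:sort}, integrated in $t$, and Proposition \ref{prop:mf} with $q=2$ show that
\begin{equation}\label{eq:tail}
\sum_{\alpha\in\mathcal R}\int|G(\alpha)\fc^t(\alpha)|^2\,\dif t\lesssim Q^{-c}\|g\|_2^2,\qquad\|\ft_n^{s,\mathcal R}\|_*\lesssim Q^{-c},
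\end{equation}
whenever $\mathcal R\subseteq\{\alpha:Q<\den\alpha\le2^{\theta s}\}$ and $\min_in_i\ge2s$.

\begin{proposition}\label{prop:app}
For large $s$ and $1\le Q\le2^{\theta s}$ we have $\|\fm_n-\ft_n^{s,Q}\|_*\lesssim Q^{-c}$ in the range $\min_in_i\ge2s$.
\end{proposition}

\subsection{Two continuous lemmas}

\begin{lemma}\label{lem:smooth}
We have $\|\Phi_n-\Phi_n^s\|_*\lesssim2^{-cs}$ over $n\in\ZZ^k$. The same holds if some of the factors $\hat\phi$ are omitted from $\Phi^s_n$.
\end{lemma}

\begin{proof}
The multipliers are dilates of one Lipschitz function $m$, with $|m(\xi)|\lesssim\min\{2^{-cs},|\xi|^{-c}\}$. Let $\Pi_\gamma m=\hat\phi(\xi_\gamma)\,m|_{\xi_\gamma=0}$. Inclusion--exclusion gives $m=\sum_Sm^S(\xi_S)\prod_{\gamma\notin S}\hat\phi(\xi_\gamma)$, where $|m^S|\lesssim2^{-cs}$ and $|m^S|\lesssim\min\{|\xi_\gamma|,|\xi_\gamma|^{-c}\}$ for each $\gamma\in S$. The sum of $|m^S|^2$ over all dyadic dilations of the variables in $S$ is therefore $O(2^{-cs})$. The other variables are handled by the strong maximal function.
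\end{proof}

Write $n=(n_1,n'')$ and $\gamma=(i,\gamma'')$. Split $\xi=(\xi^0,\xi^*)$ according to whether $\gamma''=0$ or $\gamma''\ne0$. Put
\[
\xi^0(u)\coloneqq\sum_{i=1}^{d_0}\xi_{(i,0)}u^i,\qquad\mathsf L_u\xi^*\coloneqq\Big(\sum_{i=0}^{d_0}\xi_{(i,\gamma'')}u^i\Big)_{\gamma''\ne0}.
\]
Objects indexed by $n''$ refer to $k-1$ variables. With $M=2^{n_1}$ we have
\begin{equation}\label{eq:freeze}
\fm_n(\xi)=\EE_{m\in[M,2M)\cap\ZZ}\,\ex(\xi^0(m))\,\fm_{n''}(\mathsf L_m\xi^*),
\end{equation}
and the analogous integral identity for $\Phi_n$.

\begin{lemma}\label{lem:lip}
Let $u_0$ be uniform on $[M,2M]$, and let $u,u'\in[M,2M]$ be random variables within $M/Y$ of $u_0$. For any random multiplier $|b_\omega|\le1$ independent of $n''$,
\[
\big\|\EE\,b_\omega\big(\Phi_{n''}(\mathsf L_u\beta)-\Phi_{n''}(\mathsf L_{u'}\beta)\big)\big\|_*\lesssim Y^{-c}.
\]
\end{lemma}

\begin{proof}
Rescale to $M=1$, and let $2^t$ be a small power of $Y$. By Lemma \ref{lem:smooth} we may replace $\Phi_{n''}$ with $\Phi^t_{n''}$. Denote the resulting difference by $\Delta_{n''}$.

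Call $(u_0,\beta)$ bad if $|(\mathsf L_{u_0}\beta)_{\gamma''}|<2^{-t}\max_i|\beta_{(i,\gamma'')}|$ for some $\gamma''$. For each $\beta$ this has probability $O(2^{-t/d_0})$. For the other pairs, $\Delta_{n''}$ vanishes unless $|\beta_{(i,\gamma'')}|\le2^{2t+1-\gamma''\cdot n''}$ for all $(i,\gamma'')$. Let $\chi_{n''}$ be a smooth product cutoff adapted to this box and equal to $1$ on it. Then
\[
\Delta_{n''}=\Delta_{n''}\chi_{n''}+\ind{\rm bad}\,\Delta_{n''}(1-\chi_{n''}).
\]
The second term contributes $O(2^{-ct})$ by \eqref{eq:rand}. By the mean value theorem in $u$, the first is dominated pointwise by $Y^{-1}2^{Ct}$ times the strong maximal function.
\end{proof}

\subsection{Proof of Proposition \ref{prop:app}}
We induct on $k$. Fix a small $\epsilon>0$ and put $\ft^s_n=\ft_n^{s,2^{\epsilon s}}$. By \eqref{eq:tail} it is enough to prove $\|\fm_n-\ft^s_n\|_*\lesssim2^{-cs}$.

In the range $\min_in_i\ge2s+2$ we have $\|\ft_n^{s+1}-\ft_n^s\|_*\lesssim2^{-cs}$. This follows from \eqref{eq:tail} for the new fractions, and from Lemma \ref{lem:smooth} summed over the old ones. By telescoping and symmetry, we may therefore fix $n_1\in\{2s,2s+1\}$ and let only $n''$ vary, with all its coordinates at least $2s$.

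Choose $R\ll Z\ll Y\ll Z'$, each a sufficiently large fixed power of the previous one, and all very small powers of $2^s$. Take $Y$ to be a power of two. For $\den\alpha^*\le Z$ define the disjoint sets
\[
\mathfrak N(\alpha^*)\coloneqq\{\xi:|\xi_{(i,\gamma'')}-\alpha_{(i,\gamma'')}|\le Z2^{-s}M^{-i}\text{ whenever }\gamma''\ne0\},
\]
and let $\mathfrak N$ be their union. When $k=1$ there is no variable $\xi^*$, and only \eqref{eq:weyl} below is needed.

\medskip\noindent\textit{Outside $\mathfrak N$.}
By induction we may replace $\fm_{n''}$ in \eqref{eq:freeze} by $\ft^{s,R}_{n''}$, with error $O(R^{-c})$.

We use Vinogradov's lemma \cite[Lemma 4.5]{GT} in the following form. Suppose that $\delta\le1/2$, $M\ge\delta^{-C}$, $\eta\le\delta^C$, and that $\sum_{i=0}^{d_0}\pi_im^i$ is within $\eta$ of an integer for $\delta M$ integers $m\in[M,2M)$. Then for some $1\le r'\le\delta^{-C}$, each $r'\pi_i$ is within $\delta^{-C}\eta M^{-i}$ of an integer. The case $i=0$ follows from the others by evaluating at one such $m$.

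Suppose that $\ft_{n''}^{s,R}(\mathsf L_m\xi^*)$ is not identically zero in $n''$ for at least $M/R$ values of $m$. Then for some $r\le R$ and at least $M/R^2$ values of $m$, all coordinates of $r\mathsf L_m\xi^*$ are within $R2^{-s}$ of integers. Applying the lemma to each coordinate shows that $\xi\in\mathfrak N$. Hence, by \eqref{eq:rand}, $\|\ind{\mathfrak N^c}\fm_n\|_*\lesssim R^{-c}$.

\medskip\noindent\textit{Inside $\mathfrak N$.}
Here we replace $\fm_{n''}$ by $\ft_{n''}^{s,Z}$, with error $O(Z^{-c})$. On $\mathfrak N(\alpha^*)$ write $\xi^*=\alpha^*+\beta$. The multiplier becomes
\begin{equation}\label{eq:inside}
\EE_m\ex(\xi^0(m))\,G(\mathsf L_m\alpha^*)\,\Phi^s_{n''}(\mathsf L_m\beta).
\end{equation}
There are at most $Z^{d+1}$ fractions $\alpha^*$, so we can afford an error $O(Y^{-c})$ for each of them.

Divide $[M,2M)$ into $Y$ equal intervals $J$, with left endpoints $u_J$. By Lemmas \ref{lem:smooth} and \ref{lem:lip}, the last factor in \eqref{eq:inside} may be replaced by $\Phi_{n''}(\mathsf L_{u_J}\beta)$ for $m\in J$. Put $\chi(\xi^0)=\prod_{i\ge1}\hat\phi(M^i2^{-s}\xi_{(i,0)})$. The one-variable circle method gives
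\begin{equation}\label{eq:weyl}
\EE_{m\in J\cap\ZZ}\ex(\xi^0(m))G(\mathsf L_m\alpha^*)=\sum_{\den\alpha^0\le Z'}G(\alpha^0,\alpha^*)\chi(\xi^0-\alpha^0)\frac1{|J|}\int_J\ex\big((\xi^0-\alpha^0)(u)\big)\dif u+O(Y^{-1}).
\end{equation}
Indeed, suppose that $|\xi_{(i,0)}-\alpha_{(i,0)}|\le Z'M^{-i}$ for all $i$, with some $\den\alpha^0\le Z'$. Then \eqref{eq:weyl} follows by splitting into residue classes and comparing sums with integrals. Otherwise both sides are $O(Y^{-1})$. For the left side this is Weyl's inequality \cite[Proposition 4.3]{GT} on the residue classes modulo $\den\alpha^*$. The right side has at most one nonzero term, to which van der Corput's lemma applies.

The error in \eqref{eq:weyl} is independent of $n''$, so it is acceptable by \eqref{eq:rand}. We use Lemma \ref{lem:lip} again to replace $u_J$ by $u$, and Lemma \ref{lem:smooth} to restore the cutoffs in the variables $\xi^*$. The latter costs $O(Z'^C2^{-cs})$. The result is $\sum_{\den\alpha^0\le Z'}G(\alpha)\Phi_n^s(\xi-\alpha)$, which is supported in $\mathfrak N(\alpha^*)$.

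We have shown that $\|\fm_n-\ft_n^{s,\mathcal R}\|_*\lesssim2^{-cs}$ for $\mathcal R=\{\alpha:\den\alpha^*\le Z,\ \den\alpha^0\le Z'\}$. By \eqref{eq:tail} we may replace $\ft_n^{s,\mathcal R}$ with $\ft_n^s$. \qed

\section{A large deviation inequality for Gauss sums}\label{sec:ld}

In this section $q$ is large, $\ell\coloneqq\log q$ and $\Lambda\coloneqq q\ell^3$. The constant $\tau$ is the one from Proposition \ref{prop:mf}.

\begin{theorem}\label{thm:ld}
Suppose that
\begin{equation}\label{eq:H}
[\fc_\PP]_R^2\le R^{1-\tau}\quad\text{whenever $R$ and the modulus of $\PP$ are at most }e^{10b\Lambda}.
\end{equation}
Let $\cS(x)=\sum_{\den\alpha\le e^\Lambda}G(\alpha)\fc(\alpha)\ex(\alpha\cdot x)$, and let $I\subset\ZZ^d$ be a cube with $N^d$ points, where $N\ge e^{12b\Lambda}$. Then
\[
|\{x\in I:|\cS(x)|>C_*\}|\le e^{-q}N^d,
\]
with $C_*$ depending only on $k$ and $d_0$.
\end{theorem}

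\subsection{A level inequality}
Let $\omega(\rho)$ be the number of prime factors of a squarefree integer $\rho$. Let $\mathcal L_j(R)$ be the set of fractions whose denominator has exactly $j$ distinct prime factors, all exponents at most $b$, and radical at most $R$. The next lemma is a variant of the level inequalities in \cite{KLM,GS}.

\begin{lemma}\label{lem:level}
Let $u$ be supported in $I$ with $|u|\le1$, and put $\fu(\alpha)=N^{-d}\sum_xu(x)\ex(-\alpha\cdot x)$. Let $R\ge2$ satisfy $\log R\lesssim q\ell$, and let $\PP$ have modulus $W\le e^{5b\Lambda}$. Suppose that $\delta'\ge e^{-q}$ and
\[
W'^dN^{-d}\sum_{x\in\PP'}|u(x)|\le\delta'
\]
for all $\PP'\subseteq\PP$ of modulus $W'\le WR^b$. Then
\[
\sum_{\beta\in\mathcal L_j(R)}|\fu_\PP(\beta)|^2\lesssim R^{C/\ell}\Big(\frac{Cq\ell^2}{\log R}\Big)^j\delta'^2.
\]
\end{lemma}

\begin{proof}
Choose an even integer $D$ between $q\ell^2/\log R$ and $2q\ell^2/\log R$. For vectors $a,z$ in a Hilbert space,
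\[
\|a+z\|^D\le\|a\|^D+D\|a\|^{D-2}\operatorname{Re}\langle a,z\rangle+2D^2\|a\|^{D-2}\|z\|^2+(CD\|z\|)^D.
\]
This is Taylor's formula when $\|z\|\le\|a\|/D$, and is trivial otherwise. So if $z$ is random with mean zero,
\[
\EE\|a+z\|^D\le\big(\|a\|^2+4D\,\EE\|z\|^2\big)^{D/2}+(CD)^D\EE\|z\|^D.
\]

Let $\Psi=\sum_\rho\Psi_\rho$ be a trigonometric polynomial with frequencies in $\mathcal L_j(R)$, sorted by the radical $\rho$ of the denominator. The residues $y\bmod\fp^b$ are independent, and $\Psi_\rho$ has mean zero in each of those with $\fp\mid\rho$. Apply the last inequality to one prime at a time. The first term on its right side is again a power of a Hilbert space norm, so it can be iterated. There are at most $R$ radicals, and we obtain
\begin{equation}\label{eq:hc}
(\EE|\Psi|^D)^{1/D}\le R^{1/D}\max_{\rho_1}\,(CD)^{(j+\omega(\rho_1))/2}\max_{y_1}\Big(\EE_{y\equiv y_1\,(\rho_1^b)}\Big|\sum_{\rho:\,\rho_1\mid\rho}\Psi_\rho(y)\Big|^2\Big)^{1/2}.
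\end{equation}

For squarefree $\rho_0\le R$, let $\mathcal L_{j,\rho_0}$ consist of the fractions in $\mathcal L_j(R/\rho_0)$ with denominator coprime to $\rho_0$. Let $a_j$ be the maximum of $\|\fu_{\PP'}\|_{\ell^2(\mathcal L_{j,\rho_0})}$ over all $\rho_0$ and all $\PP'\subseteq\PP$ of modulus dividing $W\rho_0^b$. Then $a_0\le\delta'$.

For a maximizing pair put $\Psi(y)=\sum_{\beta\in\mathcal L_{j,\rho_0}}\fu_{\PP'}(\beta)\ex(\beta\cdot y)$. The frequencies of $|\Psi|^D$ have denominators at most $R^{bD}\le e^\Lambda$. By \eqref{eq:restr}, H\"older's inequality and \eqref{eq:poisson},
\[
a_j^2\lesssim\delta'^{1-1/D}(\EE|\Psi|^D)^{1/D}.
\]
Let $\omega(\rho_1)=i$. On $y\equiv y_1\pmod{\rho_1^b}$, the inner sum in \eqref{eq:hc} has frequencies $\beta\in\mathcal L_{j-i,\rho_0\rho_1}$. By inclusion--exclusion, its coefficient at $\beta$ is at most $\sum_{\rho_2\mid\rho_1}|\fu_{\PP'(\rho_2)}(\rho_2^b\beta)|$ in modulus. Here $\PP'(\rho_2)\subseteq\PP'$ is the progression given by $y\equiv y_1\pmod{\rho_2^b}$. Multiplication by $\rho_2^b$ permutes $\mathcal L_{j-i,\rho_0\rho_1}$, so the $L^2$ norm in \eqref{eq:hc} is at most $2^ia_{j-i}$.

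Since $(R/\delta')^{1/D}\le R^{C/\ell}$, we arrive at
\[
a_j^2\le K\max_{0\le i\le j}(CD)^{(j+i)/2}2^ia_{j-i},\qquad K\coloneqq CR^{C/\ell}\delta'.
\]
Induction on $j$ gives $a_j\le K(4CD)^{j/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ld}}
Let $E=\{x\in I:|\cS(x)|>C_*\}$, and suppose that $|E|>e^{-q}N^d$. We show that $C_*\lesssim1$.

\medskip\noindent\textit{Step 1: choosing a progression.}
For $\PP$ of modulus $W\le e^{10b\Lambda}$ put $\delta(\PP)=W^dN^{-d}|E\cap\PP|\le2^d$. Choose $\PP$ maximizing $W^{-1/\ell}\delta(\PP)$, and let $\delta=\delta(\PP)$. Comparison with $W=1$ gives $\delta\ge e^{-q}$ and $W\le e^{2q\ell}$. Maximality also gives
\begin{equation}\label{eq:spread}
\delta(\PP')\le V^{1/\ell}\delta\quad\text{for $\PP'\subseteq\PP$ of modulus $VW$, where }V\le e^{9b\Lambda}.
\end{equation}
Let $u=\ind E\cS/|\cS|$, with $\fu$ as in Lemma \ref{lem:level}. Then $C_*\delta\le W^dN^{-d}\sum_{x\in\PP}\cS(x)\overline{u(x)}$.

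Put $Q=e^{C_1q\ell}$. The frequencies with $\den(W\alpha)>Q$ contribute $O(W^dQ^{-c})$, by \eqref{eq:poisson}, \eqref{eq:sort} and \eqref{eq:H}. This is at most $\delta$ if $C_1$ is large. All other frequencies satisfy $\den\alpha\le WQ\le e^\Lambda$, so they are unaffected by the truncation in $\cS$. By \eqref{eq:GP} and Lemma \ref{lem:gauss},
\begin{equation}\label{eq:goal}
(C_*-1)\delta\le\sum_{\den\beta\le Q}\kappa(\den\beta)^{1/2}h(\beta)|\fu_\PP(\beta)|,\qquad h(\beta)^2\coloneqq\EE_{m_0}|\fc_{\PP+\cQ(m_0)}(\beta)|^2.
\end{equation}

Factor $\den\beta=vr_0r_1$ into coprime parts. Here $v$ is the high part, $r_0$ contains the remaining primes up to $\Lambda$, and $r_1$ the remaining primes above $\Lambda$. Let $\rho$ be the radical of $r_1$ and $j=\omega(\rho)$. Put $R_j=\lceil q^{20j/\tau}\rceil$.

For fixed $v$ and $j$, divide the sum \eqref{eq:goal} into blocks $\mathcal F$. The \emph{initial} block has $\rho\le R\coloneqq R_j$. The \emph{later} blocks have $\max\{R_j,R/2\}<\rho\le R$, with $R$ a power of two. For $j=0$ there is only the initial block, with $R=1$. In a nonempty block $q^j\le\rho\le Q$, so $\log R\lesssim q\ell$. By Cauchy--Schwarz, a block contributes at most $(v^{-\sigma}\mathcal U\mathcal H)^{1/2}$, where
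\[
\mathcal U\coloneqq\sum_{\beta\in\mathcal F}\kappa(r_0)|\fu_\PP(\beta)|^2,\qquad\mathcal H\coloneqq\sum_{\beta\in\mathcal F}\kappa(r_1)h(\beta)^2.
\]

\medskip\noindent\textit{Step 2: estimating $\mathcal U$.}
Let $V_0$ be a random product of the numbers $\fp^b$, $\fp\le\Lambda$, each included independently with probability $\kappa(\fp)$. Then $r_0\mid V_0$ with probability $\kappa(r_0)$, and in that case $vV_0\beta\in\mathcal L_j(R)$. By \eqref{eq:pars},
\[
\mathcal U\le\EE_{V_0}\EE_{\PP'}\sum_{\beta'\in\mathcal L_j(R)}|\fu_{\PP'}(\beta')|^2,
\]
where $\PP'\subseteq\PP$ has modulus $vV_0W\le e^{3b\Lambda}$. By \eqref{eq:spread}, Lemma \ref{lem:level} applies on $\PP'$ with $\delta'=(vV_0R^b)^{1/\ell}\delta$. Moreover
\[
\EE V_0^{2/\ell}\le\exp\Big(C\sum_{\fp\le\Lambda}\frac{\log\fp}{\ell\,\fp}\Big)\lesssim1.
\]
Therefore
\begin{equation}\label{eq:Ub}
\mathcal U\lesssim\delta^2v^{2/\ell}R^{C/\ell}\big(Cq\ell^2/\log R\big)^j.
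\end{equation}
For $j=0$, \eqref{eq:spread} gives $\mathcal U\lesssim\delta^2v^{2/\ell}$ directly.

\medskip\noindent\textit{Step 3: estimating $\mathcal H$.}
Put $V=v\prod_{\fp\le\Lambda}\fp^b$, so that $VW\le e^{3b\Lambda}$. For $\beta\in\mathcal F$ we have $V\beta\in\mathcal B_R$. Hence \eqref{eq:pars} and \eqref{eq:H} give $\sum_{\beta\in\mathcal F}h(\beta)^2\le R^{1-\tau}$. It follows that $\mathcal H\le1$ for $j=0$, and
\begin{equation}\label{eq:H1}
\mathcal H\lesssim C^jR^{-\tau}\quad\text{for the later blocks}.
\end{equation}

For an initial block with $j\ge1$, put $A=\Lambda/\log R$. Let $V_1$ be a random product of the numbers $\fp^b$, $\Lambda<\fp\le R$, each included independently with probability $A/\fp$. Mertens' estimate gives $\EE\log V_1\le2b\Lambda$. Conditioning on $r_1\mid V_1$ and using Markov's inequality, we get
\[
\Pr\big[r_1\mid V_1\text{ and }V_1\le e^{5b\Lambda}\big]\ge\tfrac12A^j/\rho.
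\]
If $V_1\le e^{5b\Lambda}$, then \eqref{eq:pars} and the case $R=1$ of \eqref{eq:H} give $\sum_{VV_1\beta=0}h(\beta)^2\le1$. Taking expectations, and using $\kappa(r_1)\le C^j/\rho$, we obtain
\begin{equation}\label{eq:H2}
\mathcal H\lesssim(C\log R/\Lambda)^j\quad\text{for the initial block}.
\end{equation}

\medskip\noindent\textit{Step 4: summation.}
In an initial block $R^{C/\ell}\le C^j$. Since $\Lambda=q\ell^3$, estimates \eqref{eq:Ub} and \eqref{eq:H2} give
\[
v^{-\sigma}\mathcal U\mathcal H\lesssim\delta^2v^{-\sigma/2}(C/\ell)^j.
\]
In a later block $R^{\tau/4}\ge q^{5j}$, so \eqref{eq:Ub} and \eqref{eq:H1} give
\[
v^{-\sigma}\mathcal U\mathcal H\lesssim\delta^2v^{-\sigma/2}R^{-\tau/2}q^{-j}.
\]
For large $q$, the square roots of these bounds sum to $O(\delta)$ over $v$, $j$ and $R$. By \eqref{eq:goal}, $C_*\lesssim1$. \qed

\section{Endpoint maximal inequality for discrete Radon operators}\label{sec:end}

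\subsection{Final inductive argument}
We prove Theorem \ref{thm:disc} by induction on $k$. Let $q$ be large and $\Lambda=q\log^3q$. By Lemma \ref{lem:tail}, after replacing $q$ with a constant multiple, it suffices to show that
\begin{equation}\label{eq:final}
\Big|\Big\{x\in\ZZ^d:\sum_nA_n^*\ind{F_n}(x)>C(q\log^4q)^k\Big\}\Big|\lesssim e^{-cq}|F|.
\end{equation}
Put $s=\lceil C_2\Lambda\rceil$ with $C_2$ large, and $N=\lceil e^{12b\Lambda}\rceil$.

\medskip\noindent\textit{Small scales.}
Fix an index $i$ and a value $n_i<2s$, and freeze the variable $m_i$. What remains is a polynomial map in $k-1$ variables. The induction hypothesis applies to it by transference, uniformly in $m_i$. Hence the part of the sum with $\min_in_i<2s$ has $\|\cdot\|_{(q)}$ norm $O(s(q\log^4q)^{k-1})$. It satisfies \eqref{eq:final} by Chebyshev's inequality.

\medskip\noindent\textit{Large scales.}
Define $\fc^t$ by \eqref{eq:ct} with $g_n=\ind{F_n}$, and put
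\[
\cS(x,t)\coloneqq\sum_{\den\alpha\le e^\Lambda}G(\alpha)\fc^t(\alpha)\ex(\alpha\cdot x).
\]
By Proposition \ref{prop:app} and duality, the rest of the sum differs from $\cS(x,x)$ by a function of $\ell^2$ norm $O(e^{-c\Lambda}|F|^{1/2})$.

The functions $t\mapsto\fc^t(\alpha)$ have spectrum in $[-2^{-s},2^{-s}]^d$. So, by \eqref{eq:tail}, replacing $\cS(x,x)$ with $\cS(x,x-z)$, where $z\in[0,N)^d$, costs $O(N2^{-s}|F|^{1/2})$ in $\ell^2$. Both errors are acceptable. Averaging over $z$, we are left with proving
\begin{equation}\label{eq:varphi}
\int_{\RR^d}\varphi(t)\,\dif t\lesssim e^{-cq}|F|,\qquad\varphi(t)\coloneqq N^{-d}\big|\{x\in\ZZ^d\cap(t+[0,N)^d):|\cS(x,t)|>C_*\lambda\}\big|,
\end{equation}
for some $2\le\lambda\lesssim(q\log^4q)^k$. We may assume $C_*\ge1$.

Apply Proposition \ref{prop:mf} with exponent $\Lambda$. There are at most $e^{C\Lambda}$ pairs $(\PP,R)$ in \eqref{eq:H}, and $W^{d/\Lambda}\lesssim1$ for each of them. Therefore
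\[
\big\|\max_{\PP,R}R^{-(1-\tau)/2}[\fc^t_\PP]_R\big\|_{L^\Lambda(\dif t)}\lesssim L_k(\Lambda)|F|^{1/\Lambda}.
\]
Take $\lambda=CL_k(\Lambda)\simeq(q\log^4q)^k$. Outside a set of $t$ of measure $e^{-\Lambda}|F|$, the function $\lambda^{-1}\fc^t$ satisfies \eqref{eq:H}. For those $t$, Theorem \ref{thm:ld} gives $\varphi(t)\le e^{-q}$.

It remains to localize in $t$. We have $|\fc^t(\alpha)|\le\fc^t(0)$ and $\int\fc^t(0)\,\dif t\le|F|$. Put $Q=e^{q/(2d+2)}$. The set where $\fc^t(0)>Q^{-d-1}$ has measure at most $e^{q/2}|F|$, so it contributes $O(e^{-q/2}|F|)$ to \eqref{eq:varphi}. Off this set, the terms with $\den\alpha\le Q$ contribute at most $1$ to $|\cS(x,t)|$. Chebyshev's inequality and \eqref{eq:poisson} then give
\[
\varphi(t)\lesssim\sum_{Q<\den\alpha\le e^\Lambda}|G(\alpha)\fc^t(\alpha)|^2.
\]
By \eqref{eq:tail}, the integral of the right side is $O(Q^{-c}|F|)$. This proves \eqref{eq:varphi}, and hence Theorems \ref{thm:disc} and \ref{thm:main}. \qed

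\subsection{Proof of Proposition \ref{prop:sharp}}
Let $\mathcal D$ be the set of $m\in\ZZ_+^k$ with $m_1\cdots m_k$ squarefree. The polynomial $P_1$ is injective on $\mathcal D$. In a dyadic box, the proportion of $m$ with $\fp^2\mid m_1\cdots m_k$ is $O(\fp^{-2})$. Sieving out the small primes by the Chinese remainder theorem, we see that $\mathcal D$ fills a proportion $\gtrsim_k1$ of every dyadic box with sufficiently long sides. For the shift $Tx=x-1$ we have
\[
A_m^{\mathcal P}\ind{\{0\}}(P_1(m))\ge(m_1\cdots m_k)^{-1}.
\]

Let $K$ be large and $N=2^{3k^2K}$. We work on $\ZZ/N\ZZ$ with the uniform probability measure, and use the dyadic boxes with $K\le n_i\le2K$. On these boxes $P_1<N$. For $f=N\ind{\{0\}}$ it follows that $\|A_*^{\mathcal P}f\|_1\gtrsim K^k$, while the norm of $f$ in $L(\log L)^a$ is $O(K^a)$. If $K\simeq p'$, the same count gives $\|A_*^{\mathcal P}f\|_p^p\gtrsim K^k\|f\|_p^p$. This proves (a).

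Among the boxes, $\gtrsim K^{k-1}$ have the same volume $\lambda$. The values of $P_1$ on their intersections with $\mathcal D$ form a set $E$ with $|E|\gtrsim\lambda K^{k-1}$. A random choice gives a set $B$ of at most $\lceil N/|E|\rceil$ points such that $B+E$ covers half of $\ZZ/N\ZZ$. Then $f'=\lambda\ind B$ has norm $O(K^{a-k+1})$ in $L(\log L)^a$. On the other hand, $\sup_{\min_iM_i\ge2^K}A_M^{\mathcal P}f'\ge2^{-k}$ on half of the space.

Take the product of these systems along a rapidly increasing sequence $K_i$, with corresponding functions $f_i$ and $f_i'$. If $a<k$, then $\sum_iiK_i^{-k}f_i$ lies in $L(\log L)^a$ and its maximal function is not integrable. If $a<k-1$, then $\sum_iif_i'$ lies in $L(\log L)^a$. By independence and the Borel--Cantelli lemma, its averages have infinite upper limit almost everywhere. They have finite lower limit almost everywhere by Fatou's lemma, and so they diverge. \qed

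\begin{thebibliography}{99}

\bibitem{ACK} G.~I. Arkhipov, V.~N. Chubarikov, A.~A. Karatsuba, \emph{Trigonometric Sums in Number Theory and Analysis}, de Gruyter, 2004.

\bibitem{B} J. Bourgain, Pointwise ergodic theorems for arithmetic sets, \emph{Publ. Math. IH\'ES} 69 (1989), 5--45.

\bibitem{BMSW} J. Bourgain, M. Mirek, E.~M. Stein, J. Wright, On a multi-parameter variant of the Bellow--Furstenberg problem, \emph{Forum Math. Pi} 11 (2023).

\bibitem{BM} Z. Buczolich, R.~D. Mauldin, Divergent square averages, \emph{Ann. of Math.} 171 (2010), 1479--1530.

\bibitem{Ca} A.~P. Calder\'on, Ergodic theory and translation-invariant operators, \emph{Proc. Nat. Acad. Sci. USA} 59 (1968), 349--353.

\bibitem{D} N. Dunford, An individual ergodic theorem for non-commutative transformations, \emph{Acta Sci. Math. (Szeged)} 14 (1951), 1--4.

\bibitem{Fr} D.~A. Freedman, On tail probabilities for martingales, \emph{Ann. Probab.} 3 (1975), 100--118.

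\bibitem{GS} B. Green, M. Sawhney, Improved bounds for the Furstenberg--S\'ark\"ozy theorem, arXiv:2411.17448.

\bibitem{GT} B. Green, T. Tao, The quantitative behaviour of polynomial orbits on nilmanifolds, \emph{Ann. of Math.} 175 (2012), 465--540.

\bibitem{HKL} A. Hejna-\L y\.zwa, J. Kim, B. Langowski, M. Mirek, H. Song, J. Wright, Discrete analogues in harmonic analysis: Multi-parameter Radon averages, arXiv:2607.18160.

\bibitem{IW} A.~D. Ionescu, S. Wainger, $L^p$ boundedness of discrete singular Radon transforms, \emph{J. Amer. Math. Soc.} 19 (2006), 357--383.

\bibitem{KSW} Y. Karshon, S. Sternberg, J. Weitsman, Exact Euler--Maclaurin formulas for simple lattice polytopes, arXiv:math/0507572.

\bibitem{KLM} N. Keller, N. Lifshitz, O. Marcus, Sharp hypercontractivity for global functions, arXiv:2307.01356.

\bibitem{KLMP} D. Kosz, B. Langowski, M. Mirek, P. Plewa, Polynomial ergodic theorems in the spirit of Dunford and Zygmund, arXiv:2304.03802.

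\bibitem{MSW} A. Magyar, E.~M. Stein, S. Wainger, Discrete analogues in harmonic analysis: spherical averages, \emph{Ann. of Math.} 155 (2002), 189--208.

\bibitem{Mar} H. Martikainen, The Zygmund conjecture and Rey's exponential integrability conjecture, arXiv:2609.23895.

\bibitem{RS} F. Ricci, E.~M. Stein, Multiparameter singular integrals and maximal functions, \emph{Ann. Inst. Fourier} 42 (1992), 637--670.

\bibitem{STW} A. Seeger, T. Tao, J. Wright, Singular maximal functions and Radon transforms near $L^1$, \emph{Amer. J. Math.} 126 (2004), 607--647.

\bibitem{Sor} \emph{The multiparameter Soria conjecture}, preprint, arXiv:2612.37113.

\bibitem{Tr} B. Trojan, Endpoint estimates for the maximal function over prime numbers, arXiv:1907.04753.

\bibitem{Z} A. Zygmund, An individual ergodic theorem for non-commutative transformations, \emph{Acta Sci. Math. (Szeged)} 14 (1951), 103--110.

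\end{thebibliography}

\end{document}
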